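\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\re}{Re}
\newcommand{\A}{\mathcal A}\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}\newcommand{\g}{\mathfrak g}
\newcommand{\fS}{\mathfrak S}\newcommand{\fF}{\mathfrak F}
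\newcommand{\EE}{\mathbb E}\newcommand{\QQ}{\mathbb Q}
\newcommand{\be}{\mathbf 1}\newcommand{\ot}{\otimes}\newcommand{\bt}{\boxtimes}
\newcommand{\rev}{\mathrm{rev}}\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Vect}{\mathrm{Vec}}\newcommand{\sVec}{\mathrm{sVec}}

\begin{document}
\title[Exotic fusion categories]{Fusion categories are not finitely generated over groups and quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Start with finite groups, the quantum group categories $\C(\g,k)$, and any finite list of further fusion categories. Close this collection under products, subcategories, quotients, Morita equivalence, group extensions and Galois conjugation. We prove that the resulting class contains Haagerup--Izumi categories of only finitely many orders.
\end{abstract}
\maketitle

\section{Introduction}

Fusion categories have two classical sources: finite groups, and the categories $\C(\g,k)$ attached to a simple Lie algebra $\g$ and a positive integer $k$. Many more are obtained from these by products, subcategories, quotients, Morita equivalences and extensions by finite groups. These operations include the categorical forms of orbifolds, cosets and conformal extensions. We call a fusion category \emph{standard} if it arises by iterating them (Definition~\ref{standard}). Since the work of Asaeda and Haagerup \cite{AH} it has been asked whether there are truly \emph{exotic}, that is non-standard, fusion categories; see \cite{HRW,EG}. By analogy with finite simple groups, one may also ask whether finitely many sporadic generators would account for all of them.

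The main candidates are the Haagerup--Izumi categories \cite{Iz}. They were recently constructed for cyclic groups of all odd orders by Huang \cite{Hu} and by Gannon, Schopieray and Yadav \cite{GSY}. Hong, Rowell and Wang \cite{HRW} showed that the center of the Haagerup category is not a product of the known Chern--Simons categories. Morrison and Snyder \cite{MS} showed that one even part of the Haagerup subfactor is not defined over a cyclotomic field, and \cite{GSY} proves this for a Haagerup--Izumi center. Neither of these obstructions is stable under all the operations above. For instance, the other even part of the Haagerup subfactor is cyclotomic. To our knowledge, no fusion category has been proved to be non-standard.

Our main result (Theorem~\ref{main}) answers both questions. Every Haagerup--Izumi category of sufficiently large order is non-standard, and this remains true when any finite list of fusion categories is added to the generators. It rests on a general arithmetic restriction (Theorem~\ref{fields}). For example, the standard categories with quadratic dimension field have their Frobenius--Perron dimensions in a single number field.

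The proof has two parts. In Section~\ref{sections} we attach to a braided fusion category a set of almost simple \emph{sections}. We show that the sections of the center of a standard category already occur in a single $\C(\g,k)$. This uses the description of centers and subcategories by \'etale algebras due to Davydov, M\"uger, Nikshych and Ostrik \cite{DMNO}. Related results are the description of \'etale algebras in products \cite{DNO} and Natale's Jordan--H\"older theorem for weakly group-theoretical categories \cite{Na}.

One then has to control the \'etale algebras in all $\C(\g,k)$ at once. Following ideas of Ocneanu, Schopieray \cite{Sc} and Gannon \cite{Ga} bounded the levels of exceptional algebras for each fixed $\g$. In Section~\ref{algebras} we treat the classical Lie algebras of large rank. An entropy argument produces a moderately small summand of the algebra, and estimates for its monodromy then produce a summand with at most four boxes.

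We do not compute the bound on the order, so the original Haagerup category is not decided here. Throughout, quantum group categories means the $\C(\g,k)$ and their Galois conjugates; see Section~\ref{questions}.

\section{Preliminaries}

All categories are defined over $\mathbb C$.

\subsection{Dimensions}\label{dims}
We write $d_X=\FPdim(X)$, and $K(\A)$ for the field generated by the $d_X$, $X\in\A$. If $\sigma$ is an automorphism of $\overline\QQ$, then $\sigma(d_X)$ is real and $|\sigma(d_X)|\le d_X$; see \cite[Section 8]{ENO1}. Hence $\sigma(\FPdim\A)>0$, and if $\sigma$ fixes $d_X$ then it fixes the dimension of every summand of $X$. So the objects whose dimensions lie in a given number field form a fusion subcategory, cf.\ \cite{GS}.

One calls $\A$ \emph{weakly integral} if $\FPdim\A\in\mathbb Z$, or equivalently $d_X^2\in\mathbb Z$ for all simple $X$. A \emph{quotient} of $\A$ is the target of a surjective tensor functor from $\A$. Subcategories and quotients of weakly integral categories are weakly integral. The subcategory generated by all $X\ot X^*$ with $X$ simple is denoted by $\A_\ad$. The ratio $\FPdim\A/\FPdim\A_\ad$ is an integer.

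Suppose that the objects of two fusion subcategories $\A_1,\A_2$ commute up to isomorphism. The product of their regular objects is then proportional to the regular object of $\A_1\vee\A_2$. Comparing coefficients of $\be$ gives
\begin{equation}\label{join}
\FPdim(\A_1\vee\A_2)\FPdim(\A_1\cap\A_2)=\FPdim\A_1\,\FPdim\A_2 .
\end{equation}

\subsection{Centralizers}
Let $\D'$ denote the centralizer of a fusion subcategory $\D$ of a braided fusion category $\C$. By \cite[Section 3]{DGNO},
\begin{equation}\label{cent}
\FPdim\D\,\FPdim\D'=\FPdim\C\,\FPdim(\D\cap\C').
\end{equation}
If $\C$ is non-degenerate, then $\D''=\D$, $(\D_1\cap\D_2)'=\D_1'\vee\D_2'$, and $(\C_\ad)'$ is pointed. If $\C'\simeq\sVec$, then its non-trivial simple object fixes no simple object of $\C$ \cite[Proposition 2.6]{ENO2}. A symmetric fusion category without non-trivial Tannakian subcategories is $\Vect$ or $\sVec$.

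\subsection{\'Etale algebras}
Below, \emph{algebra} means connected \'etale algebra. We write $F_A:\C\to\C_A$ for the free module functor and $\C_A^0$ for the braided category of local modules. For a tensor functor $F$, let $F(\D)$ be the fusion subcategory generated by the image of $\D$. We use the following results of \cite{DMNO}.
\begin{enumerate}
\item[(E1)] If $F:\D\to\B$ is central with right adjoint $I$, then $I(\be)$ is an algebra, $F(\D)\simeq\D_{I(\be)}$, and $\FPdim F(\D)=\FPdim\D/d_{I(\be)}$ (Lemmas 3.5, 3.11).
\item[(E2)] $F_A(X)$ is local if and only if $X$ centralizes $A$ (Lemma 3.15).
\item[(E3)] Algebras in $\C_A^0$ are the same as algebras $B\supset A$ in $\C$, and $(\C_A^0)_B^0=\C_B^0$ (Proposition 3.16; see also \cite[Section 4]{FFRS}).
\item[(E4)] If $\C$ is non-degenerate, so is $\C_A^0$, and $\Z(\C_A)\simeq\C\bt(\C_A^0)^\rev$. The forgetful functor is $X\bt Y\mapsto F_A(X)\ot_AY$ (Corollary 3.30 and its proof).
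\item[(E5)] For a fusion subcategory $\B_1\subset\B$, let $\alpha(\B_1)$ be the algebra attached by (E1) to the forgetful functor from $\Z(\B)$ to the relative center $\Z_{\B_1}(\B)$. It has dimension $\FPdim\B/\FPdim\B_1$, and $\Z(\B)^0_{\alpha(\B_1)}\simeq\Z(\B_1)$ (Theorem 4.10 and its proof).
\item[(E6)] If $\M'$ is $\Vect$ or $\sVec$, then braided tensor functors from $\M$ are fully faithful (Corollary 3.26).
\end{enumerate}
The largest subobject of $A$ lying in a subcategory $\D$ is denoted by $A\cap\D$. It is the algebra attached to $F_A|_\D$.

If $A$ is the regular algebra of a Tannakian subcategory $\E=\mathrm{Rep}(G)$, we write $\C_\E^0$ for $\C_A^0$. The functor $\E'\to\C_\E^0$ is braided and surjective, and it takes a simple object to a sum of simple objects of equal dimensions. For non-degenerate $\C$ one has $\FPdim\C_\E^0=\FPdim\C/|G|^2$; see \cite[Section 4]{DGNO}. A \emph{pointed} algebra, that is, one whose simple summands are invertible, is of this form.

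\subsection{The categories $\C(\g,k)$}\label{qg}
These are unitary modular categories; see \cite{BK,We}. Their simple objects are the dominant weights of level at most $k$. The twist is $\theta_\nu=e^{2\pi ih_\nu}$, where $h_\nu=(\nu,\nu+2\rho)/2(k+h^\vee)$. Put $t_\mu=\exp(2\pi i(\mu+\rho)/(k+h^\vee))$. The unitary $S$-matrix satisfies
\begin{equation}\label{KP}
\chi_\nu(\mu):=\frac{S_{\nu\mu}}{S_{0\mu}}=\ch_\nu(t_\mu),\qquad
S_{0\mu}^2=T^{-1}\prod_\alpha|1-\alpha(t_\mu)| .
\end{equation}
Here $\alpha$ runs over all roots, and $T$ is the index in the weight lattice of $(k+h^\vee)$ times the long root lattice. There are at most $T$ simple objects. The functions $\chi_\nu$ multiply by the fusion rules, and they are orthonormal for the probability measure $P(\mu)=S_{0\mu}^2$.

For $k\ge3$ the non-trivial invertible objects have level exactly $k$. By Sawin's theorem \cite{Sa}, for $k\geq 3$ every fusion subcategory is either pointed or contains $\C(\g,k)_\ad$.

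Any algebra $A$ in $\C=\C(\g,k)$ is isomorphic to a Q-system \cite{CGGH}. Thus $\C_A$ and $F_A$ are unitary, and $\theta_A=1$. Let $S'$ be the unitary $S$-matrix of $\C_A^0$, and let $b_{Y\mu}$ be the multiplicity of $\mu$ in a simple local module $Y$. By \cite[Section 4]{KO},
\begin{equation}\label{branch}
\sum_\mu b_{Y\mu}S_{\mu\nu}=\sum_{Y'}S'_{YY'}b_{Y'\nu}.
\end{equation}
We call a weight $\mu$ \emph{local} if $b_{Y\mu}\ne0$ for some $Y$.

For classical $\g$, let $V$ be the defining representation and $N$ its dimension. Define $\kappa$ and $N_0$ as follows:
\[
\begin{array}{c|ccc}
\g&sl_N&so_N\ (N\ge5)&sp_N\\\hline
\kappa&k+N&k+N-2&2k+N+2\\
N_0&N&N-1&N+1
\end{array}
\]
Then
\begin{equation}\label{dV}
d_V=\frac{\sin(\pi N_0/\kappa)}{\sin(\pi/\kappa)}+N-N_0 .
\end{equation}
We call $(\g,k)$ \emph{reduced} if $\g$ is exceptional or $\kappa\ge2N-2$.

\section{Sections of braided fusion categories}\label{sections}

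\subsection{Centralizers and local modules}

\begin{lemma}\label{balance}
Let $F:\Z(\B)\to\B$ be the forgetful functor and let $\D\subset\Z(\B)$ be a fusion subcategory. Then
\[
\FPdim\B\,\FPdim F(\D)=\FPdim\D\,\FPdim F(\D').
\]
\end{lemma}
\begin{proof}
Let $L=I(\be)$. For $Z\in\D'$ and $X\in\D$, the half-braiding of $Z$ with $F(X)$ is inverse to that of $X$ with $F(Z)$. The latter is natural in $F(Z)$. So every morphism $F(Z)\to\be$ is a morphism in $\Z_{F(\D)}(\B)$, and therefore $L\cap\D'\subset\alpha(F(\D))$. By (E1) and (E5),
\[
\FPdim\D'/\FPdim F(\D')\le\FPdim\B/\FPdim F(\D).
\]
The same holds with $\D$ and $\D'$ interchanged. Since $\FPdim\D\,\FPdim\D'=(\FPdim\B)^2$, the product of the two inequalities is an equality. Hence both are equalities.
\end{proof}

\begin{proposition}\label{mutual}
Let $A$ be an algebra in a non-degenerate $\C$, and let $\D\subset\C$ be a fusion subcategory. Put $\N=\C_A^0$, $\Y_1=F_A(\D)\cap\N$ and $\Y_2=F_A(\D')\cap\N$.
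\begin{enumerate}
\item[(i)] $\Y_2$ is the centralizer of $\Y_1$ in $\N$.
\item[(ii)] $\Y_1$ is braided equivalent to a fusion subcategory of $\D^0_{A\cap\D}$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) For $Y_i\in\Y_i$, the module $Y_1\ot_AY_2$ is generated by the image of some $X_1\ot X_2$ under morphisms $X_i\to Y_i$, where $X_1\in\D$ and $X_2\in\D'$. The double braiding is $A$-linear and is trivial on this image. So $\Y_1$ and $\Y_2$ centralize each other.

Apply Lemma~\ref{balance} to $\B=\C_A$ and to the subcategories $\D\bt\Vect$ and $\D\bt\N^\rev$ of its center. Put $c=\FPdim\B\,\FPdim F_A(\D)/(\FPdim\D\,\FPdim F_A(\D'))$. By (E4) and \eqref{join}, the two identities read $c=\FPdim\N/\FPdim\Y_2$ and $c=\FPdim\Y_1$. Now use \eqref{cent}.

(ii) Let $B=A\cap\D$. By (E1), $X\mapsto X\ot_BA$ is a tensor equivalence $\D_B\to F_A(\D)$. Here $X$ is a $B$-submodule which generates $X\ot_BA$ over $A$. So $X$ is local whenever $X\ot_BA$ is. The braidings correspond, since both are induced by that of $\C$.
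\end{proof}

\subsection{Definition and properties of sections}

\begin{definition}
A braided fusion category $\M$ is \emph{almost simple} if it is not weakly integral, $\M'$ is $\Vect$ or $\sVec$, and every proper fusion subcategory lies in $\M'$. A \emph{section} of a braided fusion category $\C$ is an almost simple category braided equivalent to a fusion subcategory of some $\C_A^0$. We write $\Sec(\C)$ for the set of equivalence classes of sections.
\end{definition}

This is a variant of the simple and s-simple categories of \cite{DNO}. An almost simple $\M$ equals $\M_\ad$, because $\M_\ad$ is not weakly integral. Weakly integral categories have no sections. By (E3), $\Sec(\C_A^0)\subset\Sec(\C)$.

\begin{lemma}\label{transport}
If $\Phi:\C\to\D$ is a braided tensor functor, then $\Sec(\C)\subset\Sec(\D)$.
\end{lemma}
\begin{proof}
Let $\M\subset\C_A^0$ be a section, and let $B$ be a connected direct factor of the \'etale algebra $\Phi(A)$. The functor $Y\mapsto\Phi(Y)\ot_{\Phi(A)}B$ from $\C_A^0$ to $\D_B^0$ is a braided tensor functor. It is fully faithful on $\M$ by (E6).
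\end{proof}

\begin{proposition}\label{JH}
If $\C$ is non-degenerate and $\D\subset\C$, then $\Sec(\C)=\Sec(\D)\cup\Sec(\D')$.
\end{proposition}
\begin{proof}
One inclusion is Lemma~\ref{transport}. For the other, let $\M\subset\N=\C_A^0$ be almost simple. By Proposition~\ref{mutual}(ii) it suffices to show that $\M$ lies in $\Y_1$ or in $\Y_2$. Denote centralizers in $\N$ by a superscript $c$.

If $\M\not\subset\Y_1$, then $\M\cap\Y_1$ centralizes $\M$. So $\M\subset(\M\cap\Y_1)^c=\M^c\vee\Y_2$. Thus for each simple $X\in\M$ there are simple objects $W\in\M^c$ and $Y\in\Y_2$ with $Y\subset X\ot W$. The only summand of $X^*\ot X$ which lies in $\M\cap\M^c$ is $\be$. Hence $X\ot W$ is simple, and equals $Y$. It follows that $X\ot X^*\subset Y\ot Y^*$. Therefore $\M=\M_\ad\subset\Y_2$.
\end{proof}

\begin{corollary}\label{prod}
For non-degenerate categories, $\Sec(\C_1\bt\C_2)=\Sec(\C_1)\cup\Sec(\C_2)$. If $\E\subset\C$ is Tannakian and $\C$ is non-degenerate, then $\Sec(\C)=\Sec(\C_\E^0)$.
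\end{corollary}
\begin{proof}
Take $\D=\C_1$ and $\D=\E$ respectively. In the second case $\Sec(\E)=\emptyset$, and $\Sec(\E')\subset\Sec(\C_\E^0)$ by Lemma~\ref{transport}.
\end{proof}

\begin{lemma}\label{exist}
Let $\C$ be non-degenerate, and let $\sigma$ be an automorphism of $\overline\QQ$ which moves $\FPdim\C$. Then $\C$ has a section $\M$ such that $\sigma$ moves $\FPdim\M$, and the dimension of each simple object of $\M$ is a rational multiple of the dimension of a simple object of $\C$.
\end{lemma}
\begin{proof}
Replacing $\C$ by $\C_\E^0$ repeatedly, we may assume that it has no non-trivial Tannakian subcategory. Let $\M\subset\C$ be minimal among the fusion subcategories whose dimension is moved by $\sigma$. Its symmetric center is $\Vect$ or $\sVec$. If $\M_0\subsetneq\M$, then by \eqref{cent} the dimension of the centralizer of $\M_0$ in $\M$ is moved by $\sigma$. So this centralizer is $\M$.
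\end{proof}

\subsection{Standard fusion categories}

\begin{definition}\label{standard}
Let $\fF$ be a set of fusion categories. Let $\fS(\fF)$ be the smallest class of fusion categories which contains $\fF$ and all $\C(\g,k)$, and is closed under Galois conjugation, opposites, Deligne products, fusion subcategories, quotients, Morita equivalence, and graded extensions by finite groups. The members of $\fS(\emptyset)$ are called \emph{standard}.
\end{definition}

\begin{example}
The class $\fS(\fF)$ contains $\Vect$, hence all $\Vect_G^\omega$ and all weakly group-theoretical categories. With $\A$ it contains $\Z(\A)$ and every equivariantization $\A^G$, which are Morita equivalent to $\A\bt\A^{\mathrm{op}}$ and to $\A\rtimes G$. With a braided $\C$ it contains all gaugings of $\C$, and $\C_A$ and $\C_A^0$ for every algebra $A$. In particular it contains the coset categories $(\C_1\bt\C_2^\rev)_A^0$ of its braided members.
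\end{example}

\begin{theorem}\label{reduction}
Let $\A\in\fS(\fF)$. Up to Galois conjugation and reversal of the braiding, every section of $\Z(\A)$ is a section of some $\C(\g,k)$ or of the center of a member of $\fF$.
\end{theorem}
\begin{proof}
For $\A=\C(\g,k)$ we have $\Z(\A)\simeq\A\bt\A^\rev$, and Corollary~\ref{prod} applies. We check that each operation preserves the assertion. This is clear for Galois conjugates and opposites, and Morita equivalence does not change the center. For products use Corollary~\ref{prod}, and for subcategories use (E5). If $\B$ is a quotient of $\A$, then $\B^*_\B$ embeds in the dual category $\A^*_\B$ \cite[Proposition 5.3]{ENO1}, so this case follows from the preceding ones. Finally, if $\B$ is a $G$-extension of $\A$, then $\Z(\B)$ has a Tannakian subcategory $\E$ with $\Z(\B)_\E^0\simeq\Z(\A)$ \cite[Proposition 2.9]{ENO2}. Use Corollary~\ref{prod} again.
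\end{proof}

\section{\'Etale algebras in $\C(\g,k)$}\label{algebras}

This section is devoted to the following result.

\begin{theorem}\label{dichotomy}
For all but finitely many reduced pairs $(\g,k)$, the category $\C(\g,k)_A^0$ is weakly integral for every non-pointed algebra $A$.
\end{theorem}

We fix an algebra $A$ in $\C=\C(\g,k)$ and write $F=F_A$. For simple $\gamma$, the object $F(\gamma)$ is simple if and only if $A$ and $\gamma\ot\gamma^*$ have no common non-trivial summand.

\subsection{A bound for the level}
The next two lemmas go back to Ocneanu and Gannon \cite{Ga}. We give the short proofs of the forms we need.

\begin{lemma}\label{ocneanu}
Let $k\ge3$, let $A$ be non-pointed, and let $\mu$ be a non-invertible local weight. Then $A$ has a non-trivial summand in $\mu\ot\mu^*$.
\end{lemma}
\begin{proof}
Otherwise $F(\mu)$ is simple. It has a non-zero map to a local module, so it is local. By (E2), $A$ centralizes the subcategory generated by $\mu$, which contains $\C_\ad$. Thus $A$ is pointed.
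\end{proof}

\begin{lemma}\label{gannon}
If $A$ is non-pointed and $\g$ has rank $r$, then $k=O(r^4)$.
\end{lemma}
\begin{proof}
Suppose that $k/r^4$ is large. Choose a prime $\ell=O(\log k)$ not dividing $12(k+h^\vee)$, hence prime to the order of $t_0$. The weight $\mu=(\ell-1)\rho$ has level less than $k$, and $t_\mu=t_0^\ell$. So $\sum_\nu b_{\be\nu}\chi_\nu(\mu)$ is a Galois conjugate of $d_A\ne0$, and $\mu$ is local by \eqref{branch}. Since $|\rho|^2=O(r^3)$, every non-trivial $\nu\subset\mu\ot\mu^*$ has $0<h_\nu\le2\ell^2|\rho|^2/k<1$. As $\theta_A=1$, this contradicts Lemma~\ref{ocneanu}.
\end{proof}

\subsection{Young diagrams}
\emph{From here to the end of Section~\ref{four}, $\g$ is classical, $N$ is sufficiently large, and $2N-2\le\kappa\le N^5$.} Implied constants are absolute. Note that $d_V\asymp N$ and $\log T=O(N\log N)$.

A \emph{diagram} $\nu$ is a partition if $\g=so_N$ or $sp_N$. For $sl_N$ it is a pair of partitions $(\nu^+,\nu^-)$, the positive and negative parts of a $gl_N$-weight. Let $|\nu|$ be the number of boxes. Let $\|\nu\|$ be the larger of the Euclidean norms of the list of row lengths and the list of column lengths. We only use diagrams with $\|\nu\|\le N^{0.99}$. They label distinct simple objects, which are non-invertible when $\nu\neq\emptyset$. If $c(b)$ is the content of a box $b$, then
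\begin{equation}\label{norms}
\|\nu\|\le|\nu|\le\sqrt N\,\|\nu\|,\qquad |c(b)|\le\|\nu\|,\qquad\sum_b|c(b)|\le\|\nu\|^2 .
\end{equation}

In this range the fusion rules are the stable tensor product rules \cite[Section 2.1]{HTW}. These are built from Littlewood--Richardson coefficients, so they are invariant under transposing all diagrams. Consequently
\begin{equation}\label{subadd}
\nu\subset\lambda\ot\mu\quad\Longrightarrow\quad|\nu|\le|\lambda|+|\mu|,\quad\|\nu\|\le\|\lambda\|+\|\mu\| .
\end{equation}
Indeed, the bound for rows holds because $\lambda+\mu$ dominates $\nu$, and the bound for columns follows by transposition.

We call $\nu$ \emph{balanced} if $|\nu^+|=|\nu^-|$ in the case of $sl_N$, and if $|\nu|$ is even otherwise. The summands of $(V\ot V^*)^{\ot j}$ are the balanced diagrams with $|\nu|\le2j$. Put $u_0=N_0/2\kappa$ and $u_b=u_0+c(b)/\kappa$. Adding a box $b$ moves one coordinate of $\nu+\rho$ from $\pm(\kappa u_b-\frac12)$ to $\pm(\kappa u_b+\frac12)$. So for balanced $\nu$,
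\begin{equation}\label{boxes}
h_\nu=\sum_bu_b,\qquad
\ch_V(t_0^n)-\re\ch_V(t_\nu^n)=w\sin\frac{\pi n}\kappa\sum_b\sin(2\pi nu_b),
\end{equation}
where $w=2$ for $sl_N$ and $w=4$ otherwise. The imaginary part of $\ch_V(t_\nu)$ vanishes except for $sl_N$. There it equals $2\sin(\pi/\kappa)\sum_b\pm\cos(2\pi u_b)$, with sign $\pm$ on $\nu^\pm$.

\subsection{Small local weights}
Put $\psi_n(\mu)=\sum_\alpha\alpha(t_\mu)^n$, the sum being over all roots. Expressing the adjoint character through $\ch_V$ gives
\begin{equation}\label{psilow}
\psi_n(\mu)\ge\tfrac12|\ch_V(t_\mu^n)|^2-N .
\end{equation}
It also shows that, for $n\le N^{0.9}$, the function $\psi_n$ is a linear combination of the $\chi_\nu$ with $|\nu|\le2n$.

\begin{lemma}\label{hooks}
Let $H=N^{0.85}$ and $3H<n\le N^{0.9}$. In this linear combination the coefficient of $\chi_\emptyset$ is non-positive, and every other diagram which occurs has $\|\nu\|>H$.
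\end{lemma}
\begin{proof}
By the Weyl character formula, a root $\alpha$ contributes $\det(v)\chi_\nu$ if $\rho+n\alpha=v(\nu+\rho)$ with $v$ in the Weyl group, and contributes zero if $\rho+n\alpha$ is singular. If $\nu=\emptyset$, comparing lengths shows that $v$ is the reflection in $\alpha$. This proves the first claim.

Suppose that $\|\nu\|\le H$. Regard the coordinates of $\rho$ as occupying consecutive sites, taking absolute values unless $\g=sl_N$. By an \emph{edge} we mean either end of this interval for $sl_N$, and the upper end otherwise. Call a site of the interval \emph{deep} if it is at distance greater than $H$ from the edges. The coordinates of $\nu+\rho$ occupy each deep site once, and the remaining ones lie within $H$ of an edge.

Adding $n\alpha$ either moves one coordinate by $n$ or $2n$, or moves two coordinates by $n$ each. No move can both start and finish near an edge. The deep sites vacated must be the deep sites entered. So either all moves start and finish at deep sites, or one move goes from a site $x$ near an edge to a deep site $z$, and the other goes from $z$ to a site near an edge. In the latter case both moves have length $n$, so the second ends at $x$. In both cases the occupied sites are unchanged, and $\nu=\emptyset$.
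\end{proof}

\begin{proposition}\label{entropy}
Some non-empty diagram $\nu$ with $|\nu|\le N^{1.13}$ and $\|\nu\|\le3N^{0.9}$ is local.
\end{proposition}
\begin{proof}
Suppose not. Call a probability measure $Q$ on the simple objects a \emph{design} if $\EE_Q\chi_\nu=0$ for all non-empty $\nu$ in this range. By \eqref{branch}, the measures
\[
Q'(\mu)=b_{\be\mu}S_{0\mu}/S'_{\be\be},\qquad Q''(\mu)=S_{0\mu}\sum_YS'_{\be Y}b_{Y\mu}
\]
are designs, and so is $P$. The atoms of $Q''$ are roughly at least $S_{0\mu}$, whereas those of $P$ are $S_{0\mu}^2$. We will show that this is incompatible with their having the same moments.

\emph{Step 1: approximating $\log S_{0\mu}$.} Let $\epsilon(\mu)=-\sum_\alpha\log|1-\alpha(t_\mu)|$, so that $P=e^{-\epsilon}/T$. Put
\[
R=\lfloor N^{0.9}\rfloor,\quad R_0=\frac R{\log^2N},\quad t=1-\frac1{R_0},\quad\Theta=\frac{N^2\log N}{R_0}=O(N^{1.1}\log^3N).
\]
Each $z=\alpha(t_\mu)$ is a non-trivial $2\kappa$-th root of unity, so $x=R_0|1-z|\ge N^{-5}$. From $|1-tz|^2=R_0^{-2}+t|1-z|^2$ we obtain
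\[
\tfrac12\log t\le\log\frac{|1-tz|}{|1-z|}\le\tfrac12\log(1+x^{-2})\le\frac{C\log N}{1+x^2}\le\frac{C\log N}{R_0}\re\frac1{1-tz}.
\]
Expand in powers of $tz$, sum over the roots, and note that $t^R\le e^{-\log^2N}$. This gives
\begin{equation}\label{sandwich}
f_1-O(\Theta)\le\epsilon\le f_1+f_2+O(\Theta),
\end{equation}
where
\[
f_1=\sum_{n=1}^R\frac{t^n\psi_n}n,\qquad f_2=\frac{C\log N}{R_0}\sum_{n=1}^Rt^n\psi_n .
\]

\emph{Step 2: tilting.} Let $a=\lfloor N^{0.56}\rfloor$. Let $g$ be the sum of the $\chi_\nu$ over the partitions in the $a\times a$ square, scaled so that $\EE_P|g|^2=1$. For $sl_N$ we take $\nu^-=\emptyset$ here. For a design $Q$ and an integer $0\le s\le s_0=\lceil3\log N\rceil$, let $Q_s$ be the probability measure proportional to $|g|^{2s}Q$.

By \eqref{subadd}, the diagrams occurring in $|g|^{2s}$ have at most $2s_0a^2$ boxes and norm at most $2s_0a^{3/2}\le H$. Hence the integrals of $|g|^{2s}$ and of $|g|^{2s}\psi_n$, $n\le R$, are the same for all designs. Put $I_s=\EE_{P_s}\log(P_s/P)$. We claim that, for every design $Q$,
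\begin{equation}\label{energy}
\EE_{Q_s}\epsilon\le1.1\,I_s+O(\Theta).
\end{equation}
By Lemma~\ref{hooks} and orthonormality, $\EE_{P_s}\psi_n\le0$ for $3H<n\le R$. Since $\psi_n+N\ge0$ for all $n$, it follows that
\[
\EE_{P_s}f_2\le\frac{3CH\log N}{R_0}\sum_{n=1}^R\frac{t^n\,\EE_{P_s}(\psi_n+N)}n .
\]
The factor in front tends to $0$, and the sum is $\EE_{P_s}f_1+O(N\log N)$. So \eqref{sandwich} gives
\[
\EE_{Q_s}\epsilon\le\EE_{P_s}(f_1+f_2)+O(\Theta)\le1.1\,\EE_{P_s}\epsilon+O(\Theta).
\]
The entropy of $P_s$ is at most $\log T$, which means that $\EE_{P_s}\epsilon\le I_s$. This proves \eqref{energy}.

Young's graph restricted to the square has average valency $a$. Indeed, the valency is the number of corners in a lattice path with $a$ steps of each kind. Hence $\EE_{P_1}\re\chi_V\ge a/2$. By \eqref{psilow} and \eqref{sandwich},
\begin{equation}\label{I1}
I_1\ge\EE_{P_1}\epsilon\ge a^2/10 .
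\end{equation}

\emph{Step 3: comparing entropies.} Apply \eqref{energy} to $Q'$ with $s=0$. Some summand $\mu$ of $A$ then has $\epsilon(\mu)\le O(\Theta)$, so $S'_{\be\be}\ge S_{0\mu}\ge e^{-O(\Theta)}$. Now let $Q=Q''$. Since $S'_{\be Y}\ge S'_{\be\be}$, we have $-\log Q\le\epsilon/2+O(\Theta)$ on the support of $Q$. Thus
\[
\EE_{Q_s}\log(Q_s/Q)\le-\EE_{Q_s}\log Q\le0.55\,I_s+O(\Theta).
\]
The functions $\Lambda_Q(s)=\log\EE_Q|g|^{2s}$ and $\Lambda_P(s)$ are convex for real $s>0$, and they agree at $s=1,\dots,s_0$. For integers $2\le s\le s_0$ we therefore have
\[
\Lambda_Q'(s)\ge\Lambda_P(s)-\Lambda_P(s-1)\ge\Lambda_P'(s-1).
\]
It follows that
\[
\EE_{Q_s}\log(Q_s/Q)=s\Lambda_Q'(s)-\Lambda_Q(s)\ge(s-1)\Lambda_P'(s-1)-\Lambda_P(s-1)=I_{s-1}.
\]
So $I_{s-1}\le0.55\,I_s+O(\Theta)$. As $\Theta=o(a^2)$, induction from \eqref{I1} gives $I_{s_0}\ge1.5^{s_0-1}a^2/10\ge N^{2.3}$. But $I_s\le\max(-\log P)=O(N^2\log N)$ by \eqref{KP}. This is a contradiction.
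\end{proof}

\subsection{Monodromy of a diagram with itself}
Let $\tr$ be the trace normalized by $\tr(1)=1$, and put $\|x\|_2^2=\tr(x^*x)$. For simple $X,Y$, let $\varphi(X,Y)=\chi_X(Y)/d_X$ be the normalized trace of the double braiding.

Suppose that $Y$ is simple, $x\in\End(X\ot Y)$ and $y\in\End(Y\ot Z)$. Partial traces onto $Y$ are scalars, so on $X\ot Y\ot Z$ we have
\begin{equation}\label{indep}
\|xy\|_2=\|yx\|_2=\|x\|_2\|y\|_2 .
\end{equation}

\begin{lemma}\label{mono}
Let $\lambda\neq\emptyset$ be balanced with $\|\lambda\|\le N^{0.98}$. Put $m=|\lambda|$, $\tau=\varphi(V,\lambda)$ and $\delta=1-|\tau|^2$. Then:
\begin{enumerate}
\item[(i)] $\delta\asymp m/\kappa^2$ and $|1-\tau|=O(\delta)$;
\item[(ii)] $\varphi(\gamma,\lambda)=|\tau|^2+O(\delta/N)$ for each non-trivial summand $\gamma$ of $V\ot V^*$;
\item[(iii)] $|1-\varphi(\lambda,\lambda)|\ge\delta/8$.
\end{enumerate}
\end{lemma}
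\begin{proof}
(i) We have $u_b=(1+o(1))u_0$ and $u_0\le\frac14+o(1)$. So \eqref{boxes} gives $1-\re\tau\asymp m/\kappa^2$, which is $o(1)$ by \eqref{norms}. Since $\lambda$ is balanced and $|u_b-u_0|\le N/\kappa$, the imaginary part of $\tau$ is $O(m/\kappa^2)$.

(ii) For $sl_N$ use $\ch_\gamma=|\ch_V|^2-1$. In the other cases $\ch_\gamma(t)=\frac12(\ch_V(t)^2\pm\ch_V(t^2))-e$ with $e\in\{0,1\}$. Hence
\[
\chi_\gamma(\lambda)-\tau^2d_\gamma=\pm\tfrac12\bigl(\ch_V(t_\lambda^2)-\tau^2\ch_V(t_0^2)\bigr)-e\delta=O(N\delta)
\]
by \eqref{boxes}. These formulas also show that all non-trivial summands of $V\ot V^*$ and $V\ot V$ have dimension $\asymp N^2$.

(iii) Let $\sigma_1,\sigma_2$ be the braid generators, and let $\beta(X,Y,Z)=\|\sigma_1^2\sigma_2^2-\sigma_2^2\sigma_1^2\|_2^2$ on $X\ot Y\ot Z$. The full twist $z=(\sigma_1\sigma_2^2)^2$ is central, and $\sigma_1^{-1}\sigma_2^2\sigma_1=\sigma_1^{-2}z\sigma_2^{-2}$. All these braids act unitarily, so conjugation by $\sigma_1$ shows that $\beta(X,Y,Z)=\beta(Y,X,Z)$.

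The commutator does not change if we subtract from $\sigma_1^2$ and $\sigma_2^2$ their traces. So \eqref{indep} gives
\[
\beta(V,\lambda,\lambda)\le4\delta\,(1-|\varphi(\lambda,\lambda)|^2).
\]
On $\lambda\ot V\ot\lambda$ put $x=\sigma_1^2-\tau$ and $y=\sigma_2^2-\tau$. Then $\beta(\lambda,V,\lambda)=2\delta^2-2\re\tr(xyx^*y^*)$.

Consider the operator on $\End(V\ot\lambda)$ which sends $v$ to the normalized partial trace of $\sigma_1^2(1\ot v)\sigma_1^{-2}$ over the first strand. It encircles the two $V$-legs of $v$ by a loop labelled $\lambda$. Frobenius reciprocity decomposes $\End(V\ot\lambda)$ orthogonally according to the summands $\gamma$ of $V^*\ot V$, and the operator acts on the $\gamma$-component by $\varphi(\gamma,\lambda)$. Replacing $\sigma_1^2$ by $x$ changes these eigenvalues to $\varphi(\gamma,\lambda)-|\tau|^2$. The component of $y$ at $\gamma=\be$ is zero, since $\tr y=0$. So (ii) gives $\tr(xyx^*y^*)=O(\delta^2/N)$.

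Thus $\beta(\lambda,V,\lambda)\ge\delta^2$. Hence $1-|\varphi(\lambda,\lambda)|^2\ge\delta/4$, which implies (iii).
\end{proof}

\subsection{Passing to a smaller summand}
Let $\lambda$ be a simple summand of $A$, and choose an isometry $\xi:\be\to F(\lambda)$. Let $p_\nu$ be the isotypic projections of $\lambda\ot\lambda$. Define two probability measures by
\[
P^\lambda(\nu)=\tr(p_\nu),\qquad Q^\lambda(\nu)=(\xi\ot\xi)^*F(p_\nu)(\xi\ot\xi).
\]
The second is supported on summands of $A$. As $\theta_A=1$, we have
\begin{equation}\label{twists}
\EE_{P^\lambda}\theta=\varphi(\lambda,\lambda),\qquad\EE_{Q^\lambda}\theta=1 .
\end{equation}

\begin{lemma}\label{moments}
If $F(\gamma)$ is simple, then $\EE_{P^\lambda}\chi_\gamma=\EE_{Q^\lambda}\chi_\gamma=d_\gamma\,\varphi(\gamma,\lambda)^2$.
\end{lemma}
\begin{proof}
For $P^\lambda$ this is the Verlinde formula. For $Q^\lambda$, note that $\sum_\nu\chi_\gamma(\nu)p_\nu$ is the partial trace over $\gamma$ of the double braiding of $\lambda\ot\lambda$ with $\gamma$. Compressing the double braiding of $\lambda$ with $\gamma$ by $\xi$ gives an endomorphism of $F(\gamma)$. It is a scalar, and its trace shows that this scalar is $\varphi(\gamma,\lambda)$. Now use the hexagon axioms, and compress first the left and then the right copy of $\lambda$. Each contributes this scalar.
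\end{proof}

\begin{proposition}\label{shrink}
Let $\lambda$ be a balanced summand of $A$ with $m=|\lambda|\ge N^{1/4}$ and $\|\lambda\|\le N^{0.98}$. Put $r=\|\lambda\|^2/N+m^{2/3}$. Then $A$ has a non-trivial summand in $(V\ot V^*)^{\ot j}$, where $j=\lfloor\sqrt{mr}\,N^{0.002}\rfloor$.
\end{proposition}
\begin{proof}
Suppose not. Say that a function has \emph{degree at most $n$} if it is a linear combination of the $\chi_\gamma$, where $\gamma$ occurs in a word of length at most $n$ in $V,V^*$. By Lemma~\ref{moments}, $P^\lambda$ and $Q^\lambda$ agree on functions of degree at most $j$. We will approximate $\theta$ by such a function.

By \eqref{norms}--\eqref{boxes}, $h_\nu=u_0|\nu|+O(r)$ for $\nu=\lambda$ and for all $\nu\subset\lambda\ot\lambda$. The latter have $|\nu|\le2m$. Also $r=O(m)$. So for a suitable constant $C$, the function $y(\nu)=2h_\lambda+Cr-h_\nu$ on the summands of $\lambda\ot\lambda$ takes values in $[1,L-1]$, where $L=O(m)$.

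\emph{Step 1: $y$ is usually $O(r)$.} Under either measure, $\chi_V$ has mean $d_V\tau^2$. By Lemmas~\ref{moments} and~\ref{mono}(ii), its variance is
\[
\sum_{\gamma\subset V\ot V^*}d_\gamma\varphi(\gamma,\lambda)^2-d_V^2|\tau|^4=\sum_{\gamma\subset V\ot V^*}d_\gamma\bigl(\varphi(\gamma,\lambda)-|\tau|^2\bigr)^2=O(\delta^2).
\]
Put $x(\nu)=c_0(d_V-\re\chi_V(\nu))$, where $c_0=u_0/(w\sin(\pi/\kappa)\sin(2\pi u_0))\asymp\kappa$. By \eqref{boxes} and \eqref{norms}, $x(\nu)=h_\nu+O(r)$ for $\nu=\lambda$ and for $\nu\subset\lambda\ot\lambda$. The mean of $x$ is $2x(\lambda)+O(\kappa N\delta^2)$. This is $2h_\lambda+O(r)$, because $\kappa N\delta^2=O(m^2/N^2)$ and $m^2\le N\|\lambda\|^2$. The variance of $x$ is $O(\kappa^2\delta^2)=O(m\delta)$.

By Chebyshev's inequality there is $y_0\asymp r$ such that, under either measure, the event $y>y_0$ has probability $O(m\delta/r^2)=O(\delta m^{-1/3})$.

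\emph{Step 2: $y$ is close to a function of bounded degree.} For $0<u<\frac12$ write $u=\sin(2\pi u)f(\cos2\pi u)$. The function $f(z)=\arccos z/(2\pi\sqrt{1-z^2})$ is analytic in a neighborhood of $[-\frac12,1]$. For the boxes in question, $|u_b-u_0|=O(N^{-0.02})$. Replace $f$ by its Taylor polynomial of a large fixed degree at $\cos2\pi u_0$. We obtain an odd trigonometric polynomial, of bounded degree $J$, whose value at $u_b$ is $u_b+O(N^{-32})$. By \eqref{boxes} there is thus a real function $\tilde y$ of degree at most $J$ with $\tilde y=y+O(N^{-30})$.

\emph{Step 3: approximating $\theta$.} Fix a smooth function $\eta:\mathbb R\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $v\in[0,L]$ put
\[
\Psi(v)=\eta(v/y_0)\,e^{2\pi i(2h_\lambda+Cr-v)} .
\]
Then $\Psi(y(\nu))=\theta_\nu$ whenever $y(\nu)\le y_0$. Substitute $v=L\sin^2(\vartheta/2)$. On the support of $\Psi$ we have $|dv/d\vartheta|\le\sqrt{2Ly_0}$, and the higher derivatives of $v$ are at most $L$. So the $s$-th derivative of $\Psi$ with respect to $\vartheta$ is $O_s((Ly_0)^{s/2})$.

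Truncate the cosine series at $D=\lceil\sqrt{Ly_0}\,N^{0.001}\rceil$. This gives a polynomial $\Pi(v)$ of degree at most $D$ with $\Pi=\Psi+O(N^{-20})$ on $[0,L]$. By Markov's inequality, $\Pi'=O(D^2)=O(N^4)$ there. Hence $\Psi(y)=\Pi(\tilde y)+O(N^{-20})$, and $\Pi(\tilde y)$ has degree at most $JD\le j$.

Together with Step 1 and \eqref{twists}, this gives $|1-\varphi(\lambda,\lambda)|=O(\delta m^{-1/3}+N^{-20})$. Since $\delta\asymp m/\kappa^2$ and $\kappa\le N^5$, this is $o(\delta)$. That contradicts Lemma~\ref{mono}(iii).
\end{proof}

\subsection{Summands with at most four boxes}\label{four}
For small diagrams, second moments suffice. This is in the spirit of Larsen's alternative \cite{Ka}, and of the semiclassical condition on the Casimir tensor for braided commutativity in \cite{LS}.

\begin{proposition}\label{small}
Suppose that $A$ has a balanced summand $\lambda$ with $0<|\lambda|<N^{1/4}$. Then $A$ has a non-trivial summand in $(V\ot V^*)^{\ot2}$.
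\end{proposition}
\begin{proof}
Suppose not. Then $F$ is bijective on the endomorphisms of each word of length two in $V,V^*$. Let $m=|\lambda|$. Choose an isometry $\iota:\lambda\to W=V_1\ot\dots\ot V_m$, where each $V_i$ is $V$ or $V^*$. For $x\in\End(\lambda\ot W)$ put $\bar x=(1\ot\iota^*)x(1\ot\iota)$. Define two states by
\[
\omega_0(x)=\tr(\bar x),\qquad\omega_1(x)=(\xi\ot\xi)^*F(\bar x)(\xi\ot\xi).
\]
The double braiding of $\lambda$ with $W$ is $U=U_1\cdots U_m$, where $U_i=(\sigma_i\cdots\sigma_2)\sigma_1^2(\sigma_i\cdots\sigma_2)^{-1}$. By \eqref{twists}, $\omega_0(U)=\varphi(\lambda,\lambda)$ and $\omega_1(U)=1$.

Fix $i<j$. The braid $\beta=(\sigma_i\cdots\sigma_2)(\sigma_j\cdots\sigma_3)$ involves only the strands of $W$, and it conjugates $(U_1,U_2)$ to $(U_i,U_j)$. So every element of the $*$-algebra generated by $U_i,U_j$ has the form $\beta(x\ot1)\beta^{-1}$ with $x\in\End(\lambda\ot V_i\ot V_j)$.

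Let $E(x)$ be the normalized partial trace of $x$ over $\lambda$. The compression $(\xi^*\ot1)F(x)(\xi\ot1)$ lies in $F(\End(V_i\ot V_j))$. It equals $F(E(x))$, because both have the same trace against every element of this algebra, as $\lambda$ is simple. Therefore both states take the same value on $\beta(x\ot1)\beta^{-1}$, namely the scalar
\[
\iota^*\beta(E(x)\ot1)\beta^{-1}\iota\in\End(\lambda).
\]
Let $x\ge0$. A trivial summand of $V_i\ot V_j$ does not contribute to this scalar, since $\lambda$ occurs in no word of length $m-2$. The other summands have dimension $\asymp d_V^2$, so $E(x)$ is $O(\tr x)$ on them. Hence the common value is $O(\tr x)$.

Put $X_i=U_i-1$. By Lemma~\ref{mono}(i), $\|X_i\|_2^2=2-2\re\tau=O(\delta)$. The pair $(U_1,U_2)$ is conjugate to $(\sigma_1^2,\sigma_2^2)$, so $\|X_iX_j\|_2^2=O(\delta^2)$ by \eqref{indep}. Thus both states are $O(\delta)$ on $X_iX_i^*$ and $O(\delta^2)$ on $(X_iX_j)^*X_iX_j$. Now expand
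\[
U=1+\sum_iX_i+\sum_{i<j}X_iX_j+\sum_{i<j<l}X_i\,U_{i+1}\cdots U_{j-1}\,X_jX_l .
\]
The states agree on all terms outside the last sum. By the Cauchy--Schwarz inequality, both are $O(\delta^{3/2})$ on each term of the last sum. So $|1-\varphi(\lambda,\lambda)|=O(m^3\delta^{3/2})$. But $m^3\delta^{1/2}=O(m^{7/2}/N)=O(N^{-1/8})$. This contradicts Lemma~\ref{mono}(iii).
\end{proof}

\subsection{Proof of Theorem~\ref{dichotomy}}
Let $A$ be non-pointed. By Lemma~\ref{gannon}, after discarding finitely many pairs we may assume that $\g$ is classical, $N$ is large and $\kappa\le N^5$.

By Proposition~\ref{entropy} and Lemma~\ref{ocneanu}, $A$ has a non-empty balanced summand with at most $2N^{1.13}$ boxes and norm at most $6N^{0.9}$. For this summand $\sqrt{mr}=O(N^{0.965})$. Applying Proposition~\ref{shrink} if necessary, we find a non-empty balanced summand with at most $N^{0.97}$ boxes.

Let $\lambda$ be such a summand with $m=|\lambda|$ minimal. If $m\ge N^{1/4}$, then $r\le m^2/N+m^{2/3}\le2mN^{-0.03}$, and Proposition~\ref{shrink} gives a smaller one. So $m<N^{1/4}$, and then $m\le4$ by Proposition~\ref{small}. Now \eqref{boxes} gives $0<h_\lambda\le(2N_0+6)/\kappa<2$. Hence $h_\lambda=1$.

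By \cite{HKL,CKM}, algebras in $\C$ are the same as conformal extensions of the simple affine vertex algebra $L_k(\g)$, and local modules are the same as modules over the extension. The weight one space $\g'$ of the extension $A$ is a reductive Lie algebra, whose simple factors have positive integral levels \cite{DM}. It properly contains $\g$, since $h_\lambda=1$. The vertex subalgebra $A_0$ generated by $\g'$ contains the Virasoro vector, so $\g\subset\g'$ is a conformal embedding.

Since $\g'$ has no $\g$-invariants, it is semisimple, and $\g$ projects non-trivially to each factor. The Sugawara central charge of $\g$ is strictly subadditive in the level, so there is only one factor. By the classification of conformal embeddings \cite{BB,SW}, a proper conformal embedding of a simple Lie algebra of rank greater than $8$ has target $sl_n$ or $so_n$ at level one. So $\C_{A_0}^0$ is pointed or an Ising category. By (E3), $\C_A^0=(\C_{A_0}^0)_A^0$ is weakly integral. \qed

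\section{Exotic fusion categories}

\subsection{Sections of quantum group categories}

\begin{lemma}\label{levelrank}
Up to reversal of the braiding, every section of a category $\C(\g,k)$ is a section of such a category for a reduced pair.
\end{lemma}
\begin{proof}
Suppose that $(\g,k)$ is not reduced, and put $\C_1=\C(\g,k)$. The categories $\C(sl_N,1)$, $\C(so_N,1)$ and $\C(so_N,2)$ are weakly integral, so we may exclude them. In the remaining cases $\g$ at level $k$ is the first factor of a level-rank conformal embedding:
\begin{gather*}
(sl_N)_k\oplus(sl_k)_N\subset(sl_{Nk})_1,\qquad(so_N)_k\oplus(so_k)_N\subset(so_{Nk})_1,\\
(sp_{2n})_k\oplus(sp_{2k})_n\subset(so_{4nk})_1 .
\end{gather*}
Here $(so_3)_N=(sl_2)_{2N}$ and $(so_4)_N=(sl_2)_N\oplus(sl_2)_N$. Let $\C_2$ and $\C_3$ be the categories of the second factor and of the target. Then $\C_2$ is a product of categories of reduced pairs, and $\C_3$ is weakly integral.

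The embedding gives an algebra $B\in\C_1\bt\C_2$ with category of local modules $\C_3$. The algebra $B\cap\C_1$ is the commutant of the second factor. It is pointed, by the branching rules \cite{Ha}; see also \cite{JL}. By (E4), $\C_1\bt\C_2\bt\C_3^\rev$ is the center of $(\C_1\bt\C_2)_B$. Its Lagrangian algebra $L=I(\be)$ satisfies $L\cap\C_1=B\cap\C_1$.

For a Lagrangian algebra $L$ in a product $\C_1\bt\D$, one has $(\C_1)^0_{L\cap\C_1}\simeq(\D^0_{L\cap\D})^\rev$ \cite[Theorem 3.6, Proposition 3.7]{DNO}. Take $\D=\C_2\bt\C_3^\rev$. Then Corollary~\ref{prod} gives $\Sec(\C_1)\subset\Sec(\C_2^\rev)$.
\end{proof}

\begin{proposition}\label{bounded}
Fix $n$. The sections $\M$ of the categories $\C(\g,k)$ with $[K(\M):\QQ]\le n$ have bounded Frobenius--Perron dimension.
\end{proposition}
\begin{proof}
By Lemma~\ref{levelrank} we may assume that $\M\subset\C_A^0$, where $\C=\C(\g,k)$ and $(\g,k)$ is reduced. Since $\FPdim\M\le\FPdim\C$, it suffices to show that only finitely many pairs occur. By Theorem~\ref{dichotomy} we may assume that $A$ is pointed. We may also assume that $k\ge3$.

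Choose a simple $Y\in\M$ of irrational dimension. It lies in $F_A(X)$ for some simple $X$ centralizing $A$, and $d_X$ is an integer multiple of $d_Y$. So the objects of $\C$ with dimension in $K(\M)$ form a non-pointed subcategory. By Sawin's theorem, $K(\C_\ad)\subset K(\M)$.

For fixed $\g$, consider the Frobenius--Perron dimension of the adjoint representation. It is an algebraic integer of degree at most $n$, and all its conjugates are smaller than $\dim\g$ in absolute value. So it takes finitely many values. It tends to $\dim\g$ as $k\to\infty$, so $k$ is bounded.

It remains to bound $N$ for classical $\g$. The number $d_V^2$ is fixed by a subgroup of index at most $n$ in $\mathrm{Gal}(\QQ(e^{\pi i/\kappa})/\QQ)=(\mathbb Z/2\kappa)^\times$. For $\ell$ in this subgroup, \eqref{dV} gives $d_V\le1+1/|\sin(\pi\ell/\kappa)|$. Since $d_V\asymp N$ for reduced pairs, $\ell/\kappa$ is within $O(1/N)$ of an integer. The units modulo $2\kappa$ become equidistributed as $\kappa\to\infty$, and $\kappa\ge2N-2$. So the proportion of such $\ell$ tends to zero as $N\to\infty$. Hence $N$ is bounded.
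\end{proof}

\subsection{Dimensions of standard categories}

\begin{theorem}\label{fields}
Let $\fF$ be a finite set of fusion categories, and let $n\ge1$.
\begin{enumerate}
\item[(i)] The sections $\M$ of the categories $\Z(\A)$, $\A\in\fS(\fF)$, with $[K(\M):\QQ]\le n$ have bounded Frobenius--Perron dimension.
\item[(ii)] There is a single number field which contains $\FPdim\A$ for every $\A\in\fS(\fF)$ with $[K(\A):\QQ]\le n$.
\end{enumerate}
\end{theorem}
\begin{proof}
Galois conjugation and reversal preserve fusion rules. So (i) follows from Theorem~\ref{reduction} and Proposition~\ref{bounded}.

The sections in (i) have finitely many possible fusion rules, so their dimensions generate a number field $K_0$. Let $\A$ be as in (ii), and suppose that some $\sigma$ fixes $K_0$ and moves $\FPdim\A$. Since $\sigma(\FPdim\A)>0$, it also moves $\FPdim\Z(\A)=(\FPdim\A)^2$. Lemma~\ref{exist} gives a section $\M$ with $K(\M)\subset K(\Z(\A))\subset K(\A)$ whose dimension is moved by $\sigma$. This contradicts the definition of $K_0$.
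\end{proof}

\begin{example}
A near-group category of type $G+|G|$, with $|G|=n$, has irrational dimension and dimension field $\QQ(\sqrt{n^2+4n})$. So it is non-standard unless this field belongs to a fixed finite list.
\end{example}

\subsection{Haagerup--Izumi categories}
Let $G$ be an abelian group of order $n$. A \emph{Haagerup--Izumi category of order $n$} has simple objects $g$ and $gX$, $g\in G$, with fusion rules
\[
g\ot h=gh,\qquad g\ot X=gX=X\ot g^{-1},\qquad X\ot X=\be\oplus\bigoplus_{g\in G}gX .
\]

\begin{theorem}\label{main}
For every finite set $\fF$ of fusion categories there is a number $n_0$ such that $\fS(\fF)$ contains no Haagerup--Izumi category of order greater than $n_0$.
\end{theorem}
\begin{proof}
Let $\A\in\fS(\fF)$ be such a category of order $n$. Then $d=d_X=(n+\sqrt{n^2+4})/2$ is irrational, and its conjugate is $\sigma(d)=-1/d$. The number $\FPdim\Z(\A)=n^2(1+d^2)^2$ is moved by $\sigma$.

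A simple object $Z\in\Z(\A)$ has dimension $a+bd$, where $a$ and $b$ count its invertible and non-invertible summands in $\A$. We claim that $a\le3\sqrt n$. Let $h\in G$ have the largest multiplicity $e$ in $Z$, and assume $e>0$. Then $Z^{\oplus e}\subset I(h)$. The object of $\A$ underlying $I(h)$ is $\bigoplus_WW\ot h\ot W^*$, the sum being over simple objects \cite[Proposition 5.4]{ENO1}. Its invertible part is $nh\oplus nh^{-1}$. So $e^2\le2n$ and $a\le2e$, which proves the claim.

Let $\M$ be the section of $\Z(\A)$ given by Lemma~\ref{exist}. Then $K(\M)=\QQ(d)$, and $\M$ has a simple object $Y$ of irrational dimension. This dimension is a rational multiple of some $a+bd$ as above, with $b\ge1$. The norm of $d_Y$ is a non-zero integer. Therefore
\[
\FPdim\M\ge d_Y^2\ge\frac{d_Y}{|\sigma(d_Y)|}=\frac{a+bd}{|a-b/d|}\ge\frac{bd}{\max(a,b/d)}\ge\frac{\sqrt n}3 .
\]
By Theorem~\ref{fields}(i), applied to quadratic fields, $n$ is bounded.
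\end{proof}

\begin{corollary}
For every finite $\fF$, infinitely many pseudo-unitary fusion categories and infinitely many pseudo-unitary modular categories lie outside $\fS(\fF)$. In particular, exotic fusion categories exist, and no finite list of them generates all the others.
\end{corollary}
\begin{proof}
A pseudo-unitary Haagerup--Izumi category $\A$ of order $n$ exists for every odd $n\ge3$; see \cite[Theorem 1]{GSY} and \cite{Hu}. For $n>n_0$ it is not in $\fS(\fF)$. Neither is $\Z(\A)$, since $\A$ is a quotient of $\Z(\A)$.
\end{proof}

\subsection{Open questions}\label{questions}

\begin{question}
Is the Haagerup category, of order $3$, standard? Our argument reduces the corresponding question about sections to finitely many pairs $(\g,k)$, but gives no practical bound for them.
\end{question}

\begin{question}
For non-simply laced $\g$, some roots of unity give fusion categories which are not Galois conjugate to any $\C(\g,k)$. Theorem~\ref{main} allows any finite number of these as generators. Does it still hold when all of them are added? Section~\ref{algebras} uses unitarity and does not apply to them.
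\end{question}

\end{document}
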